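# Geometric progressions modulo one: Polylogarithmic discrepancy in every real base using tilted binary digits

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a general real base $\beta>1$, the best known constructions of a number $\xi$ give the sequence $\xi\beta^n$ modulo one a discrepancy of order about $N^{-1/2}$. We show that for every real $\beta>1$ there is a $\xi$ with discrepancy $(\log N)^{O(1)}/N$, which is optimal up to the exponent of the logarithm. The same holds for the joint distribution of $(\xi_1\beta_1^n,\ldots,\xi_d\beta_d^n)$. This settles Korobov's problem on jointly normal numbers for arbitrary real bases, up to logarithmic factors. Furthermore, a single $\xi$ can serve any finite set of real bases, or all real algebraic bases at once. The proof draws the binary digits of $\xi$ at random, with occasional small biases that cancel the error accumulated so far.

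## 1 Introduction

Consider a real number $\beta>1$ and the progression $\xi\beta,\xi\beta^2,\ldots$ modulo one. We ask how evenly it can be distributed when $\xi$ is chosen as favourably as possible. For a sequence $(y_n)$ in $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, evenness is measured by the discrepancy
$$D_N(y_n)=\sup_E\Big|\frac1N\#\{n\le N: y_n\in E\}-|E|\Big|,$$
where $E$ runs through the axis-parallel boxes. Every sequence has $D_N\ge c\log N/N$ for infinitely many $N$ (Schmidt, 1972). For almost every $\xi$, the discrepancy of $(\xi\beta^n)$ is much larger, of exact upper order $\sqrt{\log\log N/N}$, cf. Philipp (1975) and Fukuyama (2008).

### 1.1 Overview of results and methods

Korobov (1955, 1956) raised the problem of the fastest possible decay of the discrepancy of $(\xi\beta^n)$ and of $(\xi_1\beta_1^n,\ldots,\xi_d\beta_d^n)$ for integer bases. Levin (1999, 2001) solved it up to logarithmic factors, and Levin and Volinsky (2010) treated hyperbolic integer matrices. These constructions depend on the integer structure.

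For arbitrary real bases, Levin (1975) obtained $O(N^{-1/2}(\log N)^{d+1/2})$. Levin (1979) obtained $O(N^{-1/2}(\log N)^3)$ with one $\xi$ for countably many real bases, see also Álvarez and Becher (2017). Aistleitner et al. (2017) reached $O(N^{-1/2})$ for all integer bases simultaneously and noted that their argument extends to computable real bases. They describe $N^{-1/2}$ as a barrier for probabilistic constructions. We know of no earlier bound $o(N^{-1/2})$ even for the single base $3/2$ or $e$.

Given real numbers $\lambda_1,\ldots,\lambda_d>1$, write $\Lambda^tx=(\lambda_1^tx_1,\ldots,\lambda_d^tx_d)$.

**Theorem 1.1.** *Let $\omega_1,\omega_2,\ldots$ be a finite or infinite sequence of positive reals, called steps. In each of the cases below, the set of $\xi\in[0,1)^d$ such that*
$$D_N\big(\Lambda^{n\omega_j}\xi\big)=O\big((\log N)^{\gamma}/N\big)\quad\text{for every } j$$
*has Hausdorff dimension $d$.*

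*(a) No ratio $\omega_j/\omega_{j'}$ is a Liouville number, and $\gamma=3d+36$.*

*(b) There are $s<\infty$ steps, and $\gamma=3d+c(s)$, where $c(s)$ depends only on $s$.*

*(c) The steps are arbitrary, and $\gamma=\gamma(N)$ is any given function tending to infinity.*

No arithmetic condition is imposed on the $\lambda_i$. A single step $\omega_1=1$ gives our main application.

**Corollary 1.2.** *For all real $\beta_1,\ldots,\beta_d>1$ there are $\xi_1,\ldots,\xi_d$ such that*
$$D_N(\xi_1\beta_1^n,\ldots,\xi_d\beta_d^n)=O\big((\log N)^{3d+36}/N\big).$$

Next take $d=1$, $\lambda_1=e$ and $\omega_j=\log\beta_j$. A ratio of logarithms of real algebraic numbers greater than one is never a Liouville number (Baker, 1975, Theorem 3.1).

**Corollary 1.3.** *For any countable set of real bases $\beta>1$, there is one $\xi$ with $D_N(\xi\beta^n)=N^{-1+o(1)}$ for all of them. For a finite set, the bound can be taken to be $(\log N)^{O(1)}/N$. For the set of all real algebraic $\beta>1$, it can be taken to be $O((\log N)^{39}/N)$.*

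We construct a probability measure under which almost every $\xi$ has these properties. It resembles a Riesz product, a tool used for normal numbers by Brown et al. (1985), but its factors depend on the digits already drawn. Reducing discrepancy by small adaptive biases is the idea of the online thinning of Dwivedi et al. (2019). Our bias is linear in the past error, as in the self-balancing walk of Alweiss et al. (2021). We also use the classical approximation of lacunary sums by martingales.

The new difficulty is that the points cannot be biased one at a time. If a power of a base is close to a rational number, a bias on one point also biases its neighbours, and by a comparable amount. We call this a resonance, and we separate two kinds.

- An *exact* resonance makes two Fourier coefficients of the point set agree, so only one of them needs to be controlled. For integer bases this phenomenon goes back to Kac (1946).
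- A *drifting* resonance carries a phase which is decided by earlier digits, possibly far in the past. We show that these phases average out, uniformly over all biases that the construction might choose.

### 1.2 Outline

Section 2 fixes notation and Section 3 introduces tilted measures. Section 4 classifies the resonances. Section 5 specifies the tilts and states the error bounds, and Section 6 lists open problems. All proofs are given in the Supplemental material at the end of the paper.

## 2 Notation

Replacing each $\lambda_i$ by $\lambda_i^a$ and each $\omega_j$ by $\omega_j/a$, we assume that $\lambda_i\ge e$ for all $i$. The exponent $t$ in $\Lambda^t$ is called time.

Products of vectors, such as $pv$ or $rx$, are coordinatewise, and $h\cdot x$ is the inner product. Let $\mathbf e(z)=e^{2\pi\sqrt{-1}z}$. The spectrum of a trigonometric polynomial $f$ on $\mathbb T^d$ is the set of $h\in\mathbb Z^d$ with $\hat f(h)\neq0$. Its degree is the largest $|h_i|$ in the spectrum. The support of $h$ is $\{i:h_i\ne0\}$.

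For $t\ge0$, let $\mathcal F_t$ be the $\sigma$-algebra on $[0,1)^d$ generated by the first $\lceil t\log_2\lambda_i\rceil$ binary digits of $x_i$, for $i=1,\ldots,d$. Its atoms are boxes whose $i$th side has length in $(\lambda_i^{-t}/2,\lambda_i^{-t}]$. We write $\mathrm E$ for expectation under Lebesgue measure. If $\varphi$ is a function on $\mathbb T^d$ with mean zero in the $i$th variable, then cancelling full periods gives
$$\big|\mathrm E[\varphi(rx)\mid\mathcal F_t]\big|\le 2\|\varphi\|_\infty\,\lambda_i^t/|r_i|. \tag{2.1}$$

The height of a positive rational $\rho$ is the larger of its numerator and denominator. We have
$$|\log\rho|\ge1/\operatorname{height}(\rho)\quad\text{if }\rho\ne1. \tag{2.2}$$

We use three standard inequalities.

- **Bernstein.** If $f$ has degree at most $H$, then $\|\partial_if\|_\infty\le2\pi H\|f\|_\infty$.
- **Bohr (1935).** If a trigonometric polynomial $f$ on $\mathbb T$ has no frequency in $(-n,n)$, then its mean-zero primitive is bounded by $\|f\|_\infty/(4n)$.
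- **Freedman (1975).** Suppose martingale differences are bounded by $b$ and their conditional variances sum to at most $V$. Then their sum exceeds $a$ in modulus with probability at most $2\exp(-a^2/(2V+2ab))$.

In Sections 4 and 5 we consider $s$ steps $\omega_1,\ldots,\omega_s$ and a large power of two $N$. We call the time interval $[N,2N)$ the *stage* and put $L=\lceil\log 2N\rceil$. Constants in $O(\cdot)$ and $\ll$, and the meaning of "large", depend only on $d$, the $\lambda_i$ and these $s$ steps. A quantity is *negligible* if it is $O_K(N^{-K})$ for every $K$.

The following consequence of (2.1) and Bernstein's inequality is used without comment. Let $f$ have degree and supremum norm $N^{O(1)}$, and let $W\ge L^2$. Then $f(\Lambda^tx)$ varies negligibly on each atom of $\mathcal F_{t+W}$, and $\mathrm E[f(\Lambda^tx)\mid\mathcal F_{t-W}]$ differs negligibly from $\int f$.

## 3 Tilted digits

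**Definition 3.1.** Let $10\le a<b$ with $b-a\ge(\log b)^2$. A *tilt* on $[a,b]$ is an $\mathcal F_b$-measurable real function $g$ such that
$$\mathrm E[g\mid\mathcal F_a]=0,\qquad\|g\|_\infty\le(\log b)^{-d-2}.$$

**Lemma 3.2.** *Let $g_1,g_2,\ldots$ be tilts on pairwise disjoint intervals. There is a probability measure $\mu$ on $[0,1)^d$ whose density on $\mathcal F_t$ is*
$$\pi_t=\prod_m\big(1+\mathrm E[g_m\mid\mathcal F_t]\big).$$
*Every set of full $\mu$-measure has Hausdorff dimension $d$. Moreover, if $T$ is large, $\ell=\log T$ and $\sigma\ge T$, then*
$$\pi_{\sigma+4\ell}/\pi_{\sigma-4\ell}=1+O(\ell^{-d-2}). \tag{3.1}$$

**Remark 1.** If $\sigma<\tau$ and $X$ is $\mathcal F_\tau$-measurable, then
$$\mathrm E_\mu[X\mid\mathcal F_\sigma]=\mathrm E[X\pi_\tau/\pi_\sigma\mid\mathcal F_\sigma].$$
Only tilts whose intervals meet $(\sigma,\tau)$ contribute to $\pi_\tau/\pi_\sigma$. In particular, the digits between two consecutive tilts are uniform and independent of the past.

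## 4 Resonances

This section is deterministic.

### 4.1 Tracks and links

We first sort the steps into classes that look commensurable at the scale of the stage.

**Lemma 4.1.** *There are an integer $B$ with $L\le B\le L^{c_0(s)}$, a partition of $\{1,\ldots,s\}$ into classes, and integers $1\le n_j\le B$, such that the following hold.*

*(a) If $j$ and $j'$ are in the same class, then $|n_j\omega_j-n_{j'}\omega_{j'}|\le N^{-29}$.*

*(b) Otherwise, $|m\omega_j-m'\omega_{j'}|>N^{-30}$ for all integers $1\le m,m'\le B^5$.*

*If no ratio $\omega_j/\omega_{j'}$ is a Liouville number, one can take $B=L$.*

The remaining parameters are
$$W=B^{10},\qquad R=20sBW,\qquad\eta=L^{-2d-3},\qquad M=B^4W^2\eta^{-2}. \tag{4.1}$$

**Definition 4.2.** A *term* is a pair $(j,t)$ with $t\in\omega_j\mathbb Z$, and we denote it by its time $t$. The terms of step $j$ split into $n_j$ arithmetic progressions with difference $n_j\omega_j$, called *tracks*. Terms and tracks inherit the class of $j$.

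Let $c$ and $c'$ be tracks of the same class, possibly equal. A *link* from $c$ to $c'$ is an increasing bijection $t\mapsto t'$ from $c$ onto $c'$. It is *short* if it is not the identity map of a track and $|t'-t|\le4L$ for some $t$ in the stage.

A coordinate $i$ is *resonant* for a short link if there are coprime integers $1\le p_i,q_i\le N^3$ with $|q_i\lambda_i^{t'-t}-p_i|\le N^{-10}$ for some $t$ in the stage. In that case put
$$r_i(t)=q_i\lambda_i^{t'}-p_i\lambda_i^t.$$
For the other coordinates put $p_i=q_i=1$ and $r_i(t)=0$.

**Remark 2.** By Lemma 4.1(a), $t'-t$ varies by $O(N^{-28})$ over the stage. Hence a resonant coordinate has $|q_i\lambda_i^{t'-t}-p_i|\le2N^{-10}$ throughout the stage, and $p_i/q_i$ is unique.

There are at most $sB$ tracks. Each ordered pair of terms of the same class belongs to exactly one link. Consequently, for $X\ge1$, only $O(X)$ short links into a given track have $|t'-t|\le X$ somewhere in the stage. In particular, $O(L)$ short links enter each track.

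Resonances between different classes can be avoided.

**Lemma 4.3.** *Among any $L^3$ consecutive terms of a track in the stage, there is a term $t$ such that*
$$|q\lambda_i^{t'-t}-p|\ge e^{-W}$$
*for all $i$, all integers $1\le p,q\le N^3$, and all terms $t'$ of other classes.*

We call such a term *isolated*.

### 4.2 Exact and drifting resonances

**Lemma 4.4.** *The stage can be cut into $O(B^4)$ intervals, called segments, with the following properties. Every segment $I$ of length $T\ge R$ is at distance at least $W$ from the ends of the stage. On such a segment, each resonant coordinate $i$ of each short link is of one of two types.*

- ***Exact:*** *$|r_i(t)|\le e^{1-L^2}$ for all $t\in I$.*
- ***Drifting:*** *there is a number $\delta_i$ such that, for all $t\in I$,*
$$\lambda_i^{t-\delta_i-1}\le|r_i(t)|\le\lambda_i^{t-\delta_i+1}\quad\text{and}\quad t-\delta_i\ge T.$$

**Remark 3.** For $\beta=3/2$, the identity $2\beta^{n+1}=3\beta^n$ is an exact resonance. If $\beta$ is extremely close to $3/2$ but different from it, the phase $(2\beta-3)\beta^n\xi$ is at first almost zero and later starts to move. From then on it is decided by digits of $\xi$ that lag behind by a fixed amount.

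Fix a segment of length at least $R$, and let $u$ be a non-empty subset of $\{1,\ldots,d\}$. A short link is *$u$-exact* if every $i\in u$ is resonant and exact. A $u$-exact link is *forward* in either of two cases:

- $p_i>q_i$ for all $i\in u$;
- $p_i=q_i$ for all $i\in u$, and the link leads from a step $j$ to a step $j'>j$.

**Lemma 4.5.** *(a) The inverse of a $u$-exact link is $u$-exact, with $p_i$ and $q_i$ interchanged for $i\in u$. One of the two links is forward.*

*(b) If $i$ is exact and $p_i>q_i$, then $\log(p_i/q_i)\gg1/B$.*

*(c) If some forward $u$-exact link starts from a track $c$, then one such link has the following property: for each $i\in u$, its $p_i$ divides the $p_i$ of all the others.*

We fix a link as in (c) and call it the *successor* of $(c,u)$.

**Definition 4.6.** A frequency $h\neq0$ with support $u$ is *free* for $c$ unless $(c,u)$ has a successor whose $p_i$ divides $h_i$ for all $i\in u$. Let $Q_c$ be the Fourier projection onto the free frequencies.

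**Remark 4.** Projection onto the frequencies with support $u$ is a signed sum of $2^{|u|}$ averages over subtori. The condition that $p_i\mid h_i$ for $i\in u$ is imposed by averaging over a finite subgroup. Hence $Q_c$ is convolution with an even signed measure of total variation $O(1)$.

By Lemma 4.5(a) and (c), every short link from $c$ to $c'$ satisfies
$$\begin{gathered}\text{if }v\in\mathbb Z^d\setminus\{0\}\text{ is supported on the exact coordinates,}\\ \text{then }pv\text{ is not free for }c\text{, or }qv\text{ is not free for }c'.\end{gathered} \tag{4.2}$$

## 5 The construction

Segments shorter than $R$ receive no tilts. Fix a segment $I$ of length $T\ge R$, and put $\ell=\log T$. Note that $\ell\le L$, and that $\ell\to\infty$ as $N\to\infty$.

### 5.1 Specification of the tilts

**Rounds and controls.** Cut $I$ into *rounds* of length $R$, ignoring a shorter remainder. Cut each round into $sB$ slots of length $20W$, and give each track its own slot. The central part of length $W$ of this slot contains $L^3$ consecutive terms of the track. By Lemma 4.3 we may choose an isolated term there, which we call a *control*.

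Let $c^*$ be the set of controls of track $c$. It has one element in each round. Distinct controls are at least $19W$ apart, and each is at least $9W$ from the ends of its round.

**Frequency bands.** Let $V_0=1$. For $a\ge1$, let $V_a$ be the de la Vallée Poussin kernel with $\hat V_a(h)=1$ for $|h|\le2^{a-1}$ and $\hat V_a(h)=0$ for $|h|\ge2^a$. Put $K_0=1$ and $K_a=V_a-V_{a-1}$. For $a\geq 1$, the spectrum of $K_a$ lies in $2^{a-2}<|h|<2^a$.

Let $J$ be the least integer with $2^{J-1}\ge T^2$, and put $H=2^J<4T^2$. A *band* is a vector $k\in\{0,\ldots,J\}^d\setminus\{0\}$, and we write $|k|=\sum_ik_i$. There are $O(\ell^d)$ bands. Define
$$F_{c,k}=Q_c(K_{k_1}\otimes\cdots\otimes K_{k_d}).$$
This polynomial is real and even, it has $O(2^{|k|})$ frequencies, and by Remark 4,
$$\|F_{c,k}\|_1\ll1,\qquad\|F_{c,k}\|_\infty\ll2^{|k|}. \tag{5.1}$$
Further, $\sum_k\hat F_{c,k}(h)=1$ for every free $h$ with $\max_i|h_i|\le T^2$.

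Starting from the left end of $I$, group the rounds into *$k$-blocks* of $M_k=2^{|k|}M$ rounds. The last block may be incomplete. The partitions belonging to different bands are nested. A *run* is a union of consecutive rounds.

**Feedback.** For a term $t$, let $y_t=\Lambda^t\tilde x$, where $\tilde x$ is the lower corner of the atom of $\mathcal F_{t+W}$ containing $x$. It differs negligibly from $\Lambda^tx$.

**Definition 5.1.** To each control $t$ we attach a random polynomial $U_t=\sum_kU_{t,k}$, recursively in time. The *residual* of a run $A$ is the function
$$Z_{c,k}(A)(z)=\sum_{t\in c\cap A}F_{c,k}(z-y_t)-\sum_{t\in c^*\cap A}(F_{c,k}*U_t)(z).$$
For $t\in c^*$, let $A$ be the $k$-block preceding the one that contains $t$. If $A$ exists and $\|Z_{c,k}(A)\|_\infty\le\eta M_k$, put
$$U_{t,k}=-Z_{c,k}(A)/M_k.$$
Otherwise put $U_{t,k}=0$. Finally, let
$$g_t=\mathrm E[U_t(\Lambda^tx)\mid\mathcal F_{t+W}]-\mathrm E[U_t(\Lambda^tx)\mid\mathcal F_{t-W}].$$

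The coefficients of $U_t$ are $\mathcal F_{t-3W}$-measurable, and the spectrum of $U_{t,k}$ lies in that of $F_{c,k}$. Hence $g_t$ differs negligibly from $U_t(\Lambda^tx)$. For every $x$,
$$\|U_{t,k}\|_\infty\le\eta,\qquad\|U_t\|_\infty\ll L^d\eta,\qquad|g_t|\le L^{-d-2}. \tag{5.2}$$
Thus $g_t$ is a tilt on $[t-W,t+W]$, and these intervals are disjoint.

**Remark 5.** The residual is the part of the error that was not put there on purpose. Each block repays the residual of the previous block in equal instalments, so the total error telescopes. It remains to show that the residuals stay below the threshold $\eta M_k$.

### 5.2 Error bounds

Let $\mu$ be the measure of Lemma 3.2, formed from the tilts of Definition 5.1 inside the stage and from arbitrary tilts outside it. All estimates are uniform in the latter.

**Lemma 5.2.** *Fix a short link starting from $c$, an integer $\kappa\ge0$, and a run $A$ of at most $2^\kappa M$ rounds. Fix also a set $\Gamma$ of $O(2^\kappa)$ non-zero integer vectors, supported on the drifting coordinates and with entries bounded by $H$. Outside an event of negligible $\mu$-probability,*
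$$\Big|\sum_{t\in c^*\cap A}\psi\big(r(t)x\big)\Big|\ll\ell^{-d-2}\,2^\kappa M\,\|\psi\|_\infty$$
*simultaneously for all real trigonometric polynomials $\psi$ with spectrum in $\Gamma$.*

The uniformity in $\psi$ is essential, because the feedback may depend on the same digits as the phases $r(t)x$.

**Proposition 5.3.** *Outside an event of negligible $\mu$-probability, $\|Z_{c,k}(A)\|_\infty\le\eta M_k$ for every track $c$, every band $k$, and every initial run $A$ of every $k$-block.*

**Proposition 5.4.** *Whenever the conclusion of Proposition 5.3 holds,*
$$\Big|\sum_{t\in\omega_j\mathbb Z\cap I'}\big(\mathbf 1_E(\Lambda^tx)-|E|\big)\Big|\ll B^{27}L^{3d+3}$$
*for every $j\le s$, every box $E$, and every initial subinterval $I'$ of $I$.*

Theorem 1.1 follows by summing over segments and stages, see Appendix D.

## 6 Concluding remarks and open problems

Corollary 1.2 and Schmidt's lower bound determine the smallest discrepancy of a geometric progression up to a power of $\log N$, for every real base and in every dimension. We have not tried to optimize the exponents. For a single integer base they are weaker than those of Levin (1999), and the exact order asked for by Korobov is not determined here.

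Three further questions seem natural. Does Theorem 1.1(a) hold without the condition on the ratios of the steps? Can $\Lambda$ be replaced by an arbitrary expanding real matrix? Does every lacunary sequence have a dilate with polylogarithmic discrepancy? In the last problem a phase can stay constant for a long time without being close to zero, so Lemma 4.4 has no analogue.

---

# Supplemental material

## A Proofs for Section 3

*Proof of Lemma 3.2.* Each $\pi_t$ is a finite product, and $(\pi_t)$ is a positive martingale with mean one. Kolmogorov's extension theorem therefore gives a law for the digit sequences.

At most $t$ tilts start before time $t$, and their norms tend to zero, so $\pi_t\le e^{o(t)}$. Hence, almost surely, no coordinate ends in an infinite string of ones, and we obtain a measure $\mu$ on $[0,1)^d$. A ball of radius $e^{-t}$ is covered by atoms of $\mathcal F_t$ of total volume $O(e^{-dt})$, so its $\mu$-measure is at most $e^{-dt+o(t)}$. The mass distribution principle gives the claim on dimension.

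If a tilt interval $[a,b]$ meets $[\sigma-4\ell,\sigma+4\ell]$, then $b\ge T/2$. Its length then exceeds $8\ell$, and the tilt has norm $O(\ell^{-d-2})$. There are at most two such intervals, which proves (3.1). ∎

## B Proofs for Section 4

*Proof of Lemma 4.1.* Let $b(j,j')$ be the least $b$ such that $|m\omega_j-m'\omega_{j'}|\le N^{-30}$ for some integers $1\le m,m'\le b$. The intervals $(L^{(5s)^a},L^{(5s)^{a+1}}]$ with $0\le a\le s^2$ are disjoint. Hence one of them, say $(B_0,B_0^{5s}]$, contains none of the numbers $b(j,j')$.

Join $j$ and $j'$ by an edge when $b(j,j')\le B_0$. Let the classes be the connected components, and put $B=B_0^s$. Then (b) holds.

In each class, grow a spanning tree from a root $j$ with $n_j=1$. When a new vertex $j'$ is attached to a vertex $j$ through the pair $(m,m')$, put $n_{j'}=m'n_j$ and then multiply all earlier values by $m$. In the end all values are at most $B$, and along each tree edge $|n_j\omega_j-n_{j'}\omega_{j'}|\le BN^{-30}$. This gives (a).

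If no ratio is a Liouville number, use instead the classes of steps with rational ratios. Then the left side of (a) vanishes for suitable constants $n_j$. For different classes and $m,m'\le L^5$, we have $|m\omega_j-m'\omega_{j'}|\ge L^{-O(1)}$. So $B=L$ works. ∎

*Proof of Lemma 4.3.* Let the track belong to step $j$, and suppose that all $L^3$ terms fail. At least $L^3/(sd)$ of them fail with the same coordinate $i$ and the same step $j'$ of another class. For each of these, write $t=m\omega_j$, $t'=m'\omega_{j'}$ and $\rho=p/q$. Then
$$\big|(m'\omega_{j'}-m\omega_j)\log\lambda_i-\log\rho\big|\le2e^{-W}. \tag{B.1}$$
In particular $|t'-t|\le4L$, so the points $(m,m')$ lie in a square of side $O(L^3B)=O(B^4)$.

Fix one of the points, with fraction $\rho_0$, and subtract it from the others. Any three of the resulting vectors in $\mathbb Z^2$ satisfy a non-trivial integer relation with coefficients $O(B^8)$. The corresponding product of powers of the three numbers $\rho/\rho_0$ has height $\exp(O(B^9))$. By (B.1), its logarithm is $O(B^8e^{-W})$. Since $W=B^{10}$, (2.2) shows that the product equals one.

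Thus the numbers $\rho/\rho_0$ generate a group of rank at most two. An element of such a group is determined by the exponents of two suitably chosen primes. These exponents are $O(L)$, so $\rho$ takes only $O(L^2)$ values.

Two different terms therefore have the same $\rho$. Subtracting their inequalities (B.1) gives $|m\omega_j-m'\omega_{j'}|\le4e^{-W}$ for some positive integers $m,m'=O(B^4)$. This contradicts Lemma 4.1(b). ∎

*Proof of Lemma 4.4.* Cut at $N+W$ and $2N-W$. Now fix a short link and a resonant coordinate $i$. We have
$$r_i(t)=p_i\lambda_i^t\big(e^{z(t)}-1\big),\qquad z(t)=(t'-t)\log\lambda_i-\log(p_i/q_i),$$
where $z$ is an affine function of $t$ and $|z(t)|\le4N^{-10}$. If $z\equiv0$, the coordinate is exact throughout the stage.

Otherwise, if $z$ has a zero $t^*\in\mathbb R$, cut at the points $t^*\pm2^a$ for $a=0,1,\ldots$. Only $O(L)$ of these lie in the stage. On each resulting piece of length greater than two, $|z|$ varies by a factor of at most two. The same holds on the whole stage if $z$ is a non-zero constant. So on each such piece there is a $\delta$ with
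$$\lambda_i^{t-\delta-1}\le|r_i(t)|\le\lambda_i^{t-\delta+1}.$$

Cut this piece again at $\delta-L^2$ and at the points $\delta+2^a$ for $a=0,1,\ldots$. This makes $O(L)$ further cuts. To the left of $\delta-L^2$ the coordinate is exact. The interval $[\delta-L^2,\delta+1)$ is shorter than $R$. On any subinterval of $[\delta+2^a,\delta+2^{a+1})$ of length $T$, we have $t-\delta\ge2^a\ge T$, so the coordinate is drifting.

There are $O(LB)$ short links, and each causes $O(L^2)$ cuts. The total is $O(B^4)$. ∎

*Proof of Lemma 4.5.* Write $\rho_i=p_i/q_i$. Since $\lambda_i^t\ge e^N$, an exact coordinate satisfies
$$\big|(t'-t)\log\lambda_i-\log\rho_i\big|\le2e^{-N}\quad\text{throughout the segment.} \tag{B.2}$$

(a) Take $t$ near the middle of the segment, so that $t'$ also lies in the segment. By (B.2), the inverse link is short, and each $i\in u$ is resonant for it with fraction $1/\rho_i$. The coordinate cannot be drifting, because $|r_i(t)|\le1$. Hence the inverse link is $u$-exact.

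The logarithms of distinct fractions of height at most $N^3$ differ by at least $N^{-6}$. Consider two $u$-exact links from $c$, with fractions $\rho_i$ and $\tilde\rho_i$. By (B.2), the sign of $\rho_i-\tilde\rho_i$ (positive, zero or negative) is the same for all $i\in u$. The same holds for the sign of $\rho_i-1$. If $\rho_i=1$, then $|t'-t|\le2e^{-N}$, and since the link is not an identity, it joins different steps. So the link or its inverse is forward.

(b) Let the link lead from step $j$ to step $j'$. Applying (B.2) to two consecutive terms gives $n_j\omega_j-n_{j'}\omega_{j'}=O(e^{-N})$. Since $t\in\omega_j\mathbb Z$, $t'\in\omega_{j'}\mathbb Z$ and $t'=O(N)$, the number $n_{j'}(t'-t)$ is within $O(Ne^{-N})$ of a multiple of $\omega_j$. Thus
$$n\log\rho_i=a\,\omega_j\log\lambda_i+O(Ne^{-N}) \tag{B.3}$$
with $n=n_{j'}\le B$ and an integer $a=O(LB)$. If $\rho_i>1$, then $a\ge1$ by (2.2), and (b) follows.

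(c) Choose a forward $u$-exact link from $c$ with the smallest fractions. By the proof of (a), the same link minimizes $\rho_i$ for all $i\in u$. Let $\tilde\rho_i\ge\rho_i$ belong to another forward $u$-exact link from $c$. If $\rho_i=1$, then $p_i=1$ and there is nothing to prove.

Otherwise apply (B.3) to both links, with positive integers $n,a$ and $\tilde n,\tilde a$. The rational number $\rho_i^{n\tilde a}\tilde\rho_i^{-\tilde na}$ has height $\exp(L^{O(1)})$ and logarithm $O(e^{-N/2})$, so it equals one by (2.2). Hence $\tilde\rho_i=\rho_i^\alpha$ for a rational $\alpha\ge1$. Comparing exponents of primes gives $p_i\mid\tilde p_i$. ∎

## C Proofs for Section 5

*Proof of Lemma 5.2.* First fix $\psi$ with $\|\psi\|_\infty\le1$. Relabel the drifting coordinates as $1,\ldots,d'$ so that $\delta_1\le\cdots\le\delta_{d'}$.

Let $\psi_a$ be the average of $\psi$ over the first $a-1$ variables, minus its average over the first $a$ variables. Since $0\notin\Gamma$, we have $\psi=\sum_{a\le d'}\psi_a$. Each $\psi_a$ is bounded by two, has mean zero in variable $a$, and depends only on the variables $a,\ldots,d'$.

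Fix $a$. For a control $t$, put $\sigma=t-\delta_a\ge T$. For $a\le i\le d'$ we have $|r_i(t)|\le\lambda_i^{\sigma+1}$. By Bernstein's inequality, $\psi_a(r(t)x)$ is therefore within $O(He^{-4\ell})=O(T^{-2})$ of
$$Y_t=\mathrm E[\psi_a(r(t)x)\mid\mathcal F_{\sigma+4\ell}].$$
Since $|r_a(t)|\ge\lambda_a^{\sigma-1}$, (2.1) gives $\mathrm E[Y_t\mid\mathcal F_{\sigma-4\ell}]=O(T^{-4})$. By (3.1),
$$\mathrm E_\mu[Y_t\mid\mathcal F_{\sigma-4\ell}]=O(\ell^{-d-2}).$$

The intervals $[\sigma-4\ell,\sigma+4\ell]$ belonging to different controls are disjoint. Hence the centred variables $Y_t$ are bounded martingale differences under $\mu$. By Freedman's inequality, the sum in the lemma is $O(\ell^{-d-2}2^\kappa M)$, except with probability
$$O\big(\exp(-c\,\ell^{-2d-4}2^\kappa M)\big)=O\big(\exp(-c\,2^\kappa L^2)\big)$$
for a constant $c>0$. Here we used $M\ge L^{4d+6}$.

The real polynomials with spectrum in $\Gamma$ form a space of dimension at most $|\Gamma|$. Its unit ball in the supremum norm has a $\frac12$-net with at most $5^{|\Gamma|}=\exp(O(2^\kappa))$ elements. Outside an event of negligible probability, the estimate holds on the whole net. The sum is linear in $\psi$, so its supremum over the ball is at most twice its maximum over the net. ∎

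*Proof of Proposition 5.3.* Fix a track $c'$, a band $k$, an initial run $A$ of a $k$-block, and $z\in\mathbb T^d$. We show that, outside an event of negligible probability,
$$Z_{c',k}(A)(z)=o(\eta M_k),$$
uniformly in these choices. This is enough. By Bernstein's inequality, the supremum over $z$ is at most twice the maximum over a grid of $O(H^d)$ points, so there are only $N^{O(1)}$ choices in all.

Put $f(y)=F_{c',k}(z-y)$. By (5.1),
$$\|f\|_1\ll1,\qquad\|f\|_\infty\ll2^{|k|},\qquad\textstyle\int f^2\ll2^{|k|}.$$

**Step 1: the effect of a control.** For a short link from a track $c$ to $c'$ and a control $t\in c^*$, define
$$\Psi_t(w)=\sum_v\hat U_t(-pv)\,\hat f(qv)\,\mathbf e(v\cdot w), \tag{C.1}$$
where $v$ runs through the integer vectors supported on the resonant coordinates.

This is the convolution of $\sum_v\hat U_t(-pv)\mathbf e(v\cdot w)$ and $\sum_v\hat f(qv)\mathbf e(v\cdot w)$. After the substitutions $w=-py$ and $w=qy$, these two functions become averages of $U_t$ and of $f$ over closed subgroups. Hence
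$$\|\Psi_t\|_\infty\le\|U_t\|_\infty\|f\|_1. \tag{C.2}$$

Let $t'\in c'\cap A$. At most one control $t$ lies within $2W$ of $t'$. Define
$$C_{t'}=\begin{cases}\int fU_t&\text{if $t$ and $t'$ are the same term},\\ \Psi_t(r(t)x)&\text{if a short link maps $t$ to $t'$},\\ 0&\text{otherwise, or if there is no such $t$}.\end{cases}$$
By (5.2) and (C.2), $|C_{t'}|\ll L^d\eta$. When $t$ exists, we claim that
$$\mathrm E\big[f(\Lambda^{t'}x)\,U_t(\Lambda^tx)-C_{t'}\mid\mathcal F_{t-3W}\big]\quad\text{is negligible.} \tag{C.3}$$

Expand the product into $N^{O(1)}$ summands
$$\hat U_t(h)\hat f(h')\,\mathbf e\big((\Lambda^th+\Lambda^{t'}h')\cdot x\big),$$
where $h$ and $h'$ are non-zero and have entries bounded by $H\le N^3$. In the first case, $C_{t'}$ consists of the summands with $h'=-h$. In the second case, it consists of those with $(h,h')=(-pv,qv)$ for $v$ as in (C.1). By (2.1), it suffices to find for every other summand a coordinate $i$ with
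$$|h_i+\lambda_i^{t'-t}h_i'|\ge e^{-W}. \tag{C.4}$$
There are four cases.

- *The terms coincide.* Some $h_i+h_i'$ is a non-zero integer.
- *The terms belong to different classes.* Take $i$ with $h_i\neq0$. If $h_ih_i'\ge0$, the left side of (C.4) is at least one. Otherwise (C.4) holds because $t$ is isolated.
- *The terms are distinct, of the same class, and not joined by a short link.* Then $\lambda_i^{|t'-t|}>N^4$. For any $i$ with $h_i\ne0$, the left side is at least $1/2$.
- *The terms are joined by a short link.* Take $i$ such that $(h_i,h_i')\ne(0,0)$ and such that, if $i$ is resonant, $(h_i,h_i')$ is not a multiple of $(-p_i,q_i)$. If $h_ih_i'\ge0$, the left side is at least $\lambda_i^{-5L}$. Otherwise it exceeds $N^{-10}$, by Definition 4.2 and the uniqueness of $p_i/q_i$.

This proves (C.3).

Put $X_{t'}=f(\Lambda^{t'}x)-C_{t'}$. A control and its image under a short link lie in the same round. So, up to a negligible error,
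$$Z_{c',k}(A)(z)=\sum_{t'\in c'\cap A}X_{t'}\;+\sum_{\substack{\text{short links}\\ c\to c'}}\ \sum_{t\in c^*\cap A}\Psi_t\big(r(t)x\big). \tag{C.5}$$

**Step 2: the first sum in (C.5).** If no control is within $2W$ of $t'$, then $\pi_{t'+W}=\pi_{t'-W}$, so $\mathrm E_\mu[X_{t'}\mid\mathcal F_{t'-W}]$ is negligible.

Otherwise $\pi_{t+3W}/\pi_{t-3W}=1+g_t$. Using (C.3) and $\int f=0$, we get, up to a negligible error,
$$\mathrm E_\mu[X_{t'}\mid\mathcal F_{t-3W}]=-\mathrm E[C_{t'}g_t\mid\mathcal F_{t-3W}].$$
By (5.2), the right side is $O(\eta L^{-2})$. It vanishes unless $t'$ is a control or the image of a control under a short link, and there are $O(LM_k)$ such terms. In all cases we may condition further on $\mathcal F_{t'-5W}$, and we obtain
$$\sum_{t'\in c'\cap A}\big|\mathrm E_\mu[X_{t'}\mid\mathcal F_{t'-5W}]\big|\ll\eta M_k/L.$$

The same conditional densities are bounded by two. Hence
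$$\mathrm E_\mu[X_{t'}^2\mid\mathcal F_{t'-5W}]\ll\textstyle\int f^2+1\ll2^{|k|},\qquad|X_{t'}|\ll2^{|k|}.$$
After a negligible change, $X_{t'}$ is $\mathcal F_{t'+5W}$-measurable.

Split $c'\cap A$ into $O(W)$ subsequences with gaps of at least $10W$. Each has $O(RM_k/W)=O(BM_k)$ members, and along each the centred variables are martingale differences. Their conditional variances sum to $O(4^{|k|}BM)$. By Freedman's inequality, each centred sum is at most $L2^{|k|}\sqrt{BM}$, except with probability $O(e^{-cL^2})$.

By (4.1), the first sum in (C.5) is therefore
$$\ll\eta M_k/L+WL2^{|k|}\sqrt{BM}=\eta M_k\big(L^{-1}+LB^{-3/2}\big)=o(\eta M_k).$$

**Step 3: the second sum in (C.5).** A link contributes only if some resonant coordinate has $p_i,q_i\le H$. Then $|t'-t|\le\log H+1$. By Remark 2, only $O(\ell)$ links contribute.

Fix one of them and a band $k'$. Let $\Psi_{t,k'}$ be given by (C.1) with $U_{t,k'}$ in place of $U_t$, so that $\Psi_t=\sum_{k'}\Psi_{t,k'}$. As in (C.2), $\|\Psi_{t,k'}\|_\infty\ll\eta$.

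Let $\psi_t$ be obtained from $\Psi_{t,k'}$ by setting the exact variables equal to zero. This changes the value at $r(t)x$ negligibly. The spectra of $U_{t,k'}$ and $f$ are free for $c$ and $c'$, respectively. So by (4.2), $\psi_t$ has no constant term.

Put $\kappa=\min(|k|,|k'|)$. Consider the vectors $v$ in (C.1) for which $pv$ lies in the spectrum of $F_{c,k'}$ and $qv$ lies in the spectrum of $F_{c',k}$. There are $O(2^\kappa)$ of them. Their projections to the drifting coordinates form a deterministic set $\Gamma$ as in Lemma 5.2, and $\Gamma$ contains the spectrum of $\psi_t$.

The blocks are nested. Hence $A$ splits into at most $2^{|k|-\kappa}$ runs of at most $2^\kappa M$ rounds, each contained in one $k'$-block. On such a run, $\psi_t$ does not depend on $t$. Lemma 5.2 gives, outside an event of negligible probability,
$$\sum_{t\in c^*\cap A}\psi_t\big(r(t)x\big)\ll\ell^{-d-2}\eta M_k.$$
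Summing over $O(\ell)$ links and $O(\ell^d)$ bands $k'$, the second sum in (C.5) is $O(\eta M_k/\ell)=o(\eta M_k)$. ∎

*Proof of Proposition 5.4.* At the cost of an error $O(R)$, we may assume that $I'$ is an initial run of $I$.

Call a real polynomial $f$ of degree at most $T^2$ a *$u$-polynomial* if all its frequencies have support exactly $u$. For such $f$ put $\|f\|_*=\|\partial_uf\|_1$, where $\partial_u=\prod_{i\in u}\partial_i$. Since $f$ has mean zero in each variable of $u$, we have $\|f\|_\infty\le\|f\|_*$.

**Step 1: free frequencies.** Let $f$ be a $u$-polynomial with $Q_cf=f$. Then $f=\sum_kF_{c,k}*f$. Since the kernels are even, Definition 5.1 gives
$$\sum_{t\in c\cap I'}f(y_t)=\sum_k\int fG_k,\qquad G_k=Z_{c,k}(I')+\sum_{t\in c^*\cap I'}U_{t,k}.$$

Suppose that $I'$ consists of complete $k$-blocks $A_1,\ldots,A_m$, followed by a run $A$ of $\vartheta M_k$ rounds with $0\le\vartheta<1$. By hypothesis, the threshold in Definition 5.1 is never exceeded. Thus the controls of each complete block cancel the residual of the preceding block, and
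$$G_k=(1-\vartheta)Z_{c,k}(A_m)+Z_{c,k}(A),$$
where the first summand is absent if $m=0$. Hence $\|G_k\|_\infty\le2\eta M_k$.

Only bands with support $u$ contribute. For these, Bohr's inequality in each variable of $u$ gives $G_k=\partial_u\tilde G_k$ with
$$\|\tilde G_k\|_\infty\ll2^{-|k|}\eta M_k=\eta M.$$
We integrate by parts, sum over the bands, and replace $y_t$ by $\Lambda^tx$. This yields
$$\Big|\sum_{t\in c\cap I'}f(\Lambda^tx)\Big|\ll L^d\eta M\|f\|_*=B^{24}L^{3d+3}\|f\|_*. \tag{C.6}$$

**Step 2: the other frequencies.** Let $f$ be any $u$-polynomial. If $(c,u)$ has no successor, then $Q_cf=f$ and (C.6) applies. Otherwise let the successor lead to $c'$, and write
$$f(y)=Q_cf(y)+\varphi(py),\qquad f^+(y)=\varphi(qy).$$
The function $\varphi(py)$ is an average of translates of $f$. Therefore
$$\|Q_cf\|_*\le2\|f\|_*,\qquad\|f^+\|_*\le\|f\|_*\prod_{i\in u}\frac{q_i}{p_i}\le\|f\|_*.$$

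The successor is $u$-exact, so $\varphi(p\Lambda^tx)$ and $f^+(\Lambda^{t'}x)$ differ by a negligible multiple of $\|f\|_*$. The image of $c\cap I'$ under the successor differs from $c'\cap I'$ in $O(L)$ terms. Applying (C.6) to $Q_cf$, we get
$$\sum_{t\in c\cap I'}f(\Lambda^tx)=\sum_{t'\in c'\cap I'}f^+(\Lambda^{t'}x)+O\big(B^{24}L^{3d+3}\|f\|_*\big).$$

Now $f^+$ is again a $u$-polynomial, and we repeat the argument with $c'$ and $f^+$. Each repetition divides the degree in a variable $i\in u$ by at least $p_i/q_i$. Fewer than $s$ consecutive repetitions have $p_i=q_i$, because each of these increases the index of the step. For the other repetitions, $\log(p_i/q_i)\gg1/B$ by Lemma 4.5(b). So the process ends after $O(LB)=O(B^2)$ repetitions.

Summing over the at most $B$ tracks of step $j$, we obtain for every $u$-polynomial
$$\Big|\sum_{t\in\omega_j\mathbb Z\cap I'}f(\Lambda^tx)\Big|\ll B^{27}L^{3d+3}\|f\|_*. \tag{C.7}$$

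**Step 3: boxes.** Let $E=\prod_iE_i$. Let $E_i^+$ and $E_i^-$ be the arc $E_i$ enlarged and shrunk by $1/T$ at both ends, allowing the full circle and the empty set. Let $f_i^\pm$ be the convolution of $\mathbf 1_{E_i^\pm}$ with the Fejér kernel of degree $\lfloor T^2\rfloor$, and put $f^\pm=\bigotimes_if_i^\pm$.

The kernel has mass $O(1/T)$ outside $[-1/T,1/T]$. Hence
$$f^--O(1/T)\le\mathbf 1_E\le f^++O(1/T),\qquad\textstyle\int f^\pm=|E|+O(1/T).$$

Each $f_i^\pm$ takes values in $[0,1]$ and has total variation at most two. Split each factor into its mean and its mean-zero part. This writes $f^\pm-\int f^\pm$ as a sum of $2^d-1$ polynomials, one $u$-polynomial for each non-empty $u$, and each has $\|\cdot\|_*\le2^d$. Since $I'$ contains $O(T)$ terms, (C.7) completes the proof. ∎

## D Proof of Theorem 1.1

Fix $s$. We apply Propositions 5.3 and 5.4 to the segments of length at least $R$, and the trivial bound $O(R)$ to the others. There are $O(B^4)$ segments. Hence there is an $N_0(s)$ such that the following holds for every power of two $N\ge N_0(s)$, whatever tilts are used outside the stage. With $\mu$-probability at least $1-1/N$,
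$$\Big|\sum_{t\in\omega_j\mathbb Z\cap[N,N')}\big(\mathbf 1_E(\Lambda^tx)-|E|\big)\Big|\le B^{31}L^{3d+4} \tag{D.1}$$
for all $j\le s$, all $N'\in[N,2N]$ and all boxes $E$. The extra factor $L$ absorbs the implied constant.

Choose a non-decreasing function $s(N)$ that tends to the number of steps, finite or infinite, and satisfies $N\ge N_0(s(N))$ for all large $N$. In each sufficiently late stage, carry out the construction for the first $s(N)$ steps. The tilts of a stage are explicit functions of $x$, and their intervals lie inside that stage. So Lemma 3.2 combines all stages into one measure $\mu$.

By the Borel–Cantelli lemma, $\mu$-almost every $x$ satisfies (D.1) in all but finitely many stages. Fix such an $x$ and a step $j$. The times $\omega_j,2\omega_j,\ldots,n\omega_j$ meet $O(\log n)$ stages, and the finitely many stages in which (D.1) is not available for $j$ contribute $O(1)$. Summing (D.1) over the stages bounds $nD_n$ as follows.

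- In case (a), $B=L$ in every stage, so $nD_n=O((\log n)^{3d+36})$.
- In case (b), $B\le L^{c_0(s)}$, which gives the exponent $3d+31c_0(s)+5$.
- In case (c), we let $s(N)$ grow so slowly that the resulting bound is $O((\log n)^{\gamma(n)})$.

In each case, the set in the theorem has full $\mu$-measure. By Lemma 3.2, it has Hausdorff dimension $d$. ∎

## References

Aistleitner, C., Becher, V., Scheerer, A.-M. and Slaman, T. A. (2017). On the construction of absolutely normal numbers. *Acta Arith.* 180, 333–346.

Álvarez, N. and Becher, V. (2017). M. Levin's construction of absolutely normal numbers with very low discrepancy. *Math. Comp.* 86, 2927–2946.

Alweiss, R., Liu, Y. P. and Sawhney, M. (2021). Discrepancy minimization via a self-balancing walk. *Proc. 53rd ACM STOC*, 14–20.

Baker, A. (1975). *Transcendental Number Theory*. Cambridge University Press.

Bohr, H. (1935). Ein allgemeiner Satz über die Integration eines trigonometrischen Polynoms. *Prace Mat.-Fiz.* 43, 273–288.

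Brown, G., Moran, W. and Pearce, C. E. M. (1985). Riesz products and normal numbers. *J. London Math. Soc. (2)* 32, 12–18.

Dwivedi, R., Feldheim, O. N., Gurel-Gurevich, O. and Ramdas, A. (2019). The power of online thinning in reducing discrepancy. *Probab. Theory Related Fields* 174, 103–131.

Freedman, D. A. (1975). On tail probabilities for martingales. *Ann. Probab.* 3, 100–118.

Fukuyama, K. (2008). The law of the iterated logarithm for discrepancies of $\{\theta^nx\}$. *Acta Math. Hungar.* 118, 155–170.

Kac, M. (1946). On the distribution of values of sums of the type $\sum f(2^kt)$. *Ann. of Math.* 47, 33–49.

Korobov, N. M. (1955). Numbers with bounded quotient and their applications to questions of Diophantine approximation. *Izv. Akad. Nauk SSSR Ser. Mat.* 19, 361–380.

Korobov, N. M. (1956). On completely uniform distribution and conjunctly normal numbers. *Izv. Akad. Nauk SSSR Ser. Mat.* 20, 649–660.

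Levin, M. B. (1975). On the uniform distribution of the sequence $\{\alpha\lambda^x\}$. *Math. USSR-Sb.* 27, 183–197.

Levin, M. B. (1979). On absolutely normal numbers. *Moscow Univ. Math. Bull.* 34, 32–39.

Levin, M. B. (1999). On the discrepancy estimate of normal numbers. *Acta Arith.* 88, 99–111.

Levin, M. B. (2001). On normal lattice configurations and simultaneously normal numbers. *J. Théor. Nombres Bordeaux* 13, 483–527.

Levin, M. B. and Volinsky, I. L. (2010). Discrepancy estimate of normal vectors (the case of hyperbolic matrices). *Unif. Distrib. Theory* 5.

Philipp, W. (1975). Limit theorems for lacunary series and uniform distribution mod 1. *Acta Arith.* 26, 241–251.

Schmidt, W. M. (1972). Irregularities of distribution VII. *Acta Arith.* 21, 45–50.
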